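\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\pc}{^{\wedge}_p}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
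\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\holim}{holim}

\title{Homotopy coherent actions of odd order groups\\ on odd-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A homotopy coherent action of a finite group $G$ on a manifold $M$ is a smooth $M$-bundle over $BG$. Every smooth action gives one, and Reinhold asked for which pairs $(G,M)$ there are others. We show that there are uncountably many others whenever $G$ is non-trivial of odd order and $M$ is compact and oriented, of odd dimension at least~$7$. These actions are non-trivial on every non-trivial subgroup, and yet they are supported in a disc. In particular, $G$ acts coherently on a disc fixing its boundary, and on closed manifolds which have no periodic homeomorphism of odd order. The actions come from a $p$-adic bundle of $6$-dimensional Euclidean spaces over $\Sigma^6BU$, which we construct from families of supersingular abelian varieties by means of embedding calculus.
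\end{abstract}

\section{Introduction}
Actions of finite groups on manifolds cannot be localized. A periodic diffeomorphism of a connected manifold is an isometry for some metric, so it is the identity as soon as it fixes an open set, or a non-empty boundary. An action is therefore a global feature of a manifold, and some manifolds have none. Much of what is known about actions is obtained from the Borel construction, which replaces an action by a fiber bundle, and it is natural to ask how much of this rigidity the bundle retains.

\paragraph{Homotopy coherent actions.}
For a compact smooth manifold $M$, let $\Diff_\partial(M)$ be the group of diffeomorphisms fixing the boundary. A symmetry of $M$ with group $G$ can be taken to mean
\begin{enumerate}[(A)]
\item\label{strict} a homomorphism $G\to\Diff_\partial(M)$, or
\item\label{coherent} a map $BG\to B\Diff_\partial(M)$, that is, a smooth $M$-bundle over $BG$ with trivialized boundary.
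\end{enumerate}
An object of type~\ref{coherent} is a \emph{homotopy coherent action}. It is \emph{kinetic} if it is homotopic to the map induced by an object of type~\ref{strict}. Reinhold asked for which pairs $(G,M)$ there are non-kinetic actions~\cite[Question~2]{Rei}, and found examples with $G=SU(2)$. For finite groups, examples appeared only recently. Krannich and Randal-Williams~\cite{KRW26} gave some on spheres, for $SL_2(\F_5)$ acting on $S^2$ and for cyclic groups acting on exotic spheres. Non-kinetic actions on $4$-manifolds were constructed by Kang, Park and Taniguchi~\cite{KPT}.

\paragraph{Coherent actions supported in a disc.}
We answer Reinhold's question for all groups of odd order and all oriented manifolds of odd dimension $d\geq7$. For every such pair with $G\neq1$ there are uncountably many non-kinetic actions, each of which is non-trivial on every non-trivial subgroup (Theorem~\ref{main}). The reason is that coherent actions \emph{can} be localized: ours factor through $B\Diff_\partial(D^d)$. We know of no earlier essential map from the classifying space of a finite group to this space.

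By smoothing theory, a bundle of Euclidean spaces of rank at most $d$ over $\Sigma^{d+1}BG$ gives a coherent action on $D^d$. Vector bundles only give the trivial action, by Miller's theorem~\cite{Mil}. We thus need topological bundles of bounded rank, over an infinite-dimensional base, with characteristic classes in unbounded degrees. Weiss~\cite{Wei15} discovered that the Pontryagin classes of a Euclidean bundle need not vanish above the range allowed for vector bundles. Galatius and Randal-Williams~\cite{GRW} then showed that they are algebraically independent in a fixed rank, and Krannich and Kupers~\cite{KK} that each of them is non-zero on some bundle of rank~$6$ over a sphere. These results are rational, whereas $BG$ is rationally trivial. Our main construction is, for every prime $p$, a single map
\[
\varphi:\Sigma^6BU\longrightarrow B\STop(6)\pc
\]
whose $L$-classes are the odd components of the Chern character, up to powers of~$2$ (Theorem~\ref{bundle}).

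As in~\cite{Wei15}, we use embedding calculus to produce bundles with fiber $\#^g(S^3\times S^3)$, and signatures to compute their $L$-classes. Two further ingredients give $p$-adic control. The first is that the obstructions to building such a bundle with prescribed monodromy vanish $p$-adically in the limit over subgroups of finite index in $\Sp_{2g}(\Z)$. The second is that Grassmannians map to this limit with non-zero signature classes, because they parametrize abelian varieties in positive characteristic. The same contrast is known in the lowest degree. Mapping class groups computed by finite stages of embedding calculus are residually finite, by work of Mezher~\cite{Mez}, while smooth ones need not be~\cite{KRW20}, because of a theorem of Deligne~\cite{Del}. The use of Frobenius to construct $p$-adic maps goes back to Quillen~\cite{Qui}, and the \'etale homotopy type of the moduli of abelian varieties is related to symplectic $K$-theory in~\cite{FGV}.

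\paragraph{Plan of the paper.}
Section~\ref{euclidean} explains how Euclidean bundles give coherent actions, and how to tell these actions apart. Section~\ref{completions} collects the facts about completions that we need and proves a lifting property. The map $\varphi$ is constructed in Section~\ref{construction}. We obtain the actions from it in Section~\ref{actions}, and discuss the remaining cases in Section~\ref{conclusion}.

\section{Euclidean bundles and smooth bundles}
\label{euclidean}
We write $\Top(d)$ for the group of homeomorphisms of $\R^d$, and $\STop(d)$ for the subgroup preserving the orientation. A Euclidean bundle is identified with its classifying map.

\subsection{Signatures of families}
Let $K$ denote complex $K$-theory with $2$ inverted, $\beta$ the Bott class, and $\psi$ the Adams operation $\psi^2$. This operation is stable and multiplicative, and corresponds under the Chern character to multiplication by $2^i$ in degree $2i$.

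An oriented Euclidean bundle $\zeta$ has a Hirzebruch class $L(\zeta)=1+L_1(\zeta)+\cdots$ in rational cohomology. It also has a natural and multiplicative Thom class $\Delta(\zeta)$ in $K$-theory, due to Sullivan, whose Chern character is $L(\zeta)^{-1}$ times the ordinary Thom class; see~\cite{Sul} and~\cite[Chapter~5]{MM}. The unit
\[
\theta(\zeta)=\psi\Delta(\zeta)/\Delta(\zeta)
\]
in the $K$-theory of the base depends only on the stable class of $\zeta$, and takes sums to products. When the base is a suspension, products of reduced classes vanish, so that
\begin{equation}
\label{ch-theta}
\ch(\theta(\zeta)-1)=\sum_{k\geq1}(1-4^k)L_k(\zeta).
\end{equation}

Let $\pi:E\to B$ be an oriented topological fiber bundle whose fiber is a closed $d$-manifold, with vertical tangent bundle $T$. The Pontryagin--Thom map and the class $\Delta(-T)$ define a Gysin map $\pi_!:K^0(E)\to K^{-d}(B)$. We write $\Lambda$ for the complex vector bundle on $B\Sp_{2g}(\Z)$ obtained from $B\Sp_{2g}(\R)\simeq BU(g)$. Its complex structure is chosen so that, over quotients of the Siegel upper half-space, $\Lambda$ is the Lie algebra of the universal abelian variety. We use two cases of the family signature theorem~\cite[Theorems~2.5 and~3.1]{RW}.

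\begin{proposition}[Family signature theorem]
\label{signature}
With the above notation:
\begin{enumerate}[(i)]
\item if $d$ is odd, then $\pi_!(1)$ vanishes on every finite subcomplex of $B$;
\item if the fiber is $\#^g(S^3\times S^3)$, and $\Lambda$ is pulled back along the monodromy, then
\[
\int_\pi L_k(T)=\varepsilon\,2^{2k-2}\ch_{2k-3}(\Lambda)\qquad(k\geq2),
\]
where $\varepsilon=\pm1$ depends only on conventions.
\end{enumerate}
\end{proposition}

\subsection{Smoothing theory}
Let $M$ be a compact connected oriented smooth manifold of dimension $d\geq5$, with tangent bundle $\tau$. Let $\cG$ be the grouplike monoid of Euclidean bundle maps $\tau\to\tau$ which cover a homotopy equivalence and are the identity over the boundary. Let $\cG^{O}$ be its analogue for vector bundle maps. The derivative is a map of monoids $D:\Homeo_\partial(M)\to\cG$, and induces an equivariant map of homotopy quotients
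\begin{equation}
\label{derivative}
\Homeo_\partial(M)/\Diff_\partial(M)\longrightarrow\cG/\cG^{O}.
\end{equation}
The group $\Homeo_\partial(D^d)$ is contractible, and Morlet's theorem says that for $M=D^d$ the map~\eqref{derivative} gives an equivalence
\[
B\Diff_\partial(D^d)\simeq\Omega^d_0(\Top(d)/O(d)),
\]
where the subscript denotes the component of the base point; see~\cite{BL} and~\cite[Essay~V]{KS}. We fix an embedded disc $D^d$ in the interior of $M$.

\begin{definition}
Given a pointed connected space $X$ and a pointed map $f:\Sigma^{d+1}X\to B\STop(d)$, we write $\alpha_M(f)$ for the composite
\[
X\to\Omega^d_0\Top(d)\to\Omega^d_0(\Top(d)/O(d))\simeq B\Diff_\partial(D^d)\to B\Diff_\partial(M),
\]
in which the first map is adjoint to $f$ and the last one extends diffeomorphisms by the identity.
\end{definition}

Since $\Homeo_\partial(D^d)$ is contractible, the bundle $\alpha_M(f)$ is topologically trivialized, that is, it comes with a lift to $\Homeo_\partial(M)/\Diff_\partial(M)$. By naturality of the derivative, the image of this lift under~\eqref{derivative} is the class of the map $\gamma(f):X\to\cG$ which regards $f$ as a family of automorphisms of $\tau$ covering the identity and supported in the disc.

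\subsection{Distinguishing coherent actions}
Let $C$ be a group of odd prime order $p$. By Atiyah's theorem~\cite{Ati}, $K^1(BC)=0$ and $R=\widetilde K^0(BC)$ is the tensor product of $\Z_p$ with the augmentation ideal of the representation ring of $C$. In particular, $R$ is torsion-free.

\begin{lemma}
\label{adams}
For a finite pointed complex $Y$, the group $\widetilde K^0(BC\wedge\Sigma Y)$ has no non-zero phantom classes, and the operations $\psi$ and $\psi-1$ on it become invertible after tensoring with~$\Q$.
\end{lemma}
\begin{proof}
The standard even-dimensional skeleta of $BC$ have finite reduced homology, so the relevant $\lim^1$ term vanishes. Since $R$ is flat, the group is $R\otimes\widetilde K^0(\Sigma Y)$. Rationally, this is the sum over $i\geq1$ of the groups $R\otimes H^{2i}(\Sigma Y;\Q)$, on which $\psi$ acts as $\psi|_R\otimes2^i$. The operation $\psi|_R$ has finite order because it permutes the characters of $C$. Hence neither $0$ nor $1$ is an eigenvalue of~$\psi$.
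\end{proof}

\begin{proposition}
\label{detection}
Suppose that $d$ is odd, and let $f_1,f_2:\Sigma^{d+1}BC\to B\STop(d)$. If $\alpha_M(f_1)$ and $\alpha_M(f_2)$ are homotopic as pointed maps, then $\theta(f_1)=\theta(f_2)$.
\end{proposition}
\begin{proof}
Extending by the identity to the double of $M$ if necessary, we may suppose that $M$ is closed. We put $f=f_2-f_1$ and $w=\theta(f)-1$, and show that $w=0$.

The two lifts to $\Homeo(M)/\Diff(M)$ become homotopic in $B\Diff(M)$, so they differ by a pointed map $h:BC\to\Homeo(M)$. Applying~\eqref{derivative}, we find that $\gamma(f_2)^{-1}\cdot Dh\cdot\gamma(f_1)$ lifts to a pointed map $BC\to\cG^{O}$. Miller's theorem~\cite{Mil} says that $Z\to\Map(BC,Z)$ is an equivalence for every finite-dimensional complex $Z$, and this property of $Z$ is preserved by homotopy limits. It therefore holds for $\cG^{O}$, which is a union of components of the space of sections of a bundle over $M$ whose fiber is the frame bundle of $M$. Thus the lift is null, and $Dh\simeq\gamma(f)$.

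Let $\pi:E\to\Sigma BC$ be the topological $M$-bundle with clutching function $h$. The homotopy $Dh\simeq\gamma(f)$ gives a fiber homotopy equivalence $E\simeq\Sigma BC\times M$, equal to the identity over the base point, under which the vertical tangent bundle $T$ is stably isomorphic to $\tau\oplus c^*f$. Here $c:\Sigma BC\times M\to\Sigma BC\wedge S^d$ is given by the collapse onto the disc.

By uniqueness of the fiberwise Spivak fibration, this equivalence also identifies the stable spherical fibrations of $-T$ and $-\tau$, compatibly with the Pontryagin--Thom maps. The two Thom classes are then related by $\Delta(-T)=(1+v)\Delta(-\tau)$ for some $v\in\widetilde K^0(\Sigma BC\wedge M_+)$. Writing $\pr$ for the projection of the trivial bundle, we obtain
\[
\pi_!(1)=\pr_!(1+v)
\qquad\text{and}\qquad
\frac{\psi(1+v)}{1+v}=\frac{\theta(\tau)}{\theta(T)}=\frac1{1+c^*w}.
\]
Products vanish on $\Sigma BC\wedge M_+$, so the second equation reads $(\psi-1)v=-c^*w$.

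We now tensor all the groups with $\Q$. By Lemma~\ref{adams}, we can write $w=(1-\psi)y$, and it follows that $v=c^*y$. We have $\pi_!(1)=0$ by Proposition~\ref{signature}(i) and the absence of phantom classes, and $\pr_!(1)=0$ because $K^{-d}(\ast)=0$. Hence $\pr_!(c^*y)=0$. But $\pr_!\,c^*$ is the suspension isomorphism, up to sign. So $y=0$ and $w$ is a torsion element of $\widetilde K^0(\Sigma^{d+1}BC)\cong R$, which means that $w=0$.
\end{proof}

\section{Completions}
\label{completions}
In this section and the next one, $p$ is a fixed prime and $X\pc$ denotes the Bousfield--Kan completion of $X$. The facts recalled without proof can be found in~\cite{BK}.

\subsection{Basic properties}
A \emph{finite $p$-space} is a connected space with finitely many non-zero homotopy groups, all of which are finite $p$-groups. Such a space is $p$-complete. Let $Q_sX=P_s((\F_p)_sX)$ be the $s$-th Postnikov section of the $s$-th stage of the Bousfield--Kan tower. We have $X\pc\simeq\holim_sQ_sX$. If $X$ is connected, with finite mod~$p$ homology in each degree, then each $Q_sX$ is a finite $p$-space. In this case, for a finite pointed complex $Y$, the set of pointed homotopy classes
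\[
[Y,X\pc]=\lim\nolimits_s[Y,Q_sX]
\]
is profinite. A class in $H^i(X;\Z)$ induces a map $X\pc\to K(\Z_p,i)$, and so a continuous function $[Y,X\pc]\to H^i(Y;\Z_p)$. When $X$ has finitely generated homology groups, clearing denominators allows us to pull back rational classes of $X$ to $H^*(Y;\Q_p)$. Prescribing the pullbacks of such classes defines a closed subset of $[Y,X\pc]$. We will repeatedly use the fact that an inverse limit of non-empty compact Hausdorff spaces is non-empty.

On nilpotent spaces with finitely generated homotopy groups, completion has the effect of $p$-completing these groups. The \emph{fiber lemma}~\cite[II.5.1]{BK} says that completion preserves a fiber sequence of connected spaces, provided that the fundamental group of the base acts nilpotently on each mod~$p$ homology group of the fiber.

\subsection{Automorphisms of presheaves}
Embedding calculus approximates a manifold by a diagram of configuration spaces. We isolate the properties of this diagram that matter here.

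\begin{definition}
A presheaf of spaces $X$ on an $\infty$-category $\mathcal C$ is \emph{admissible} when
\begin{itemize}[label={---},itemsep=0pt]
\item $\mathcal C$ has finitely many objects up to equivalence, and its mapping spaces are equivalent to finite complexes,
\item the values of $X$ are equivalent to simply connected finite complexes,
\item $X$ can be obtained from representable presheaves by finite colimits.
\end{itemize}
\end{definition}

We write $\Aut(X)$ for the space of self-equivalences of $X$. Completions and Postnikov sections of presheaves are taken objectwise.

\begin{lemma}
\label{aut}
If $X$ is admissible and $i\geq1$, then $\pi_i\Aut(X)$ is finitely generated, and completion induces an isomorphism $\pi_i\Aut(X)\otimes\Z_p\cong\pi_i\Aut(X\pc)$.
\end{lemma}
\begin{proof}
Since $\Map(X\pc,X\pc)\simeq\Map(X,X\pc)$, we have to compare $\Map(X,X)$ with $\Map(X,X\pc)$. For a presheaf of abelian groups $A$, put $H^j(X;A)=\pi_0\Map(X,K(A,j))$. As $X$ is built from finitely many representables, these groups vanish for $j$ above a bound independent of $A$, are finitely generated when the values of $A$ are, and commute with $-\otimes\Z_p$.

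The values of $X$ are simply connected, so its Postnikov tower gives fiber sequences
\[
\Map(X,P_tX)\to\Map(X,P_{t-1}X)\to\Map(X,K(\pi_tX,t+1)).
\]
There are similar sequences for the target $X\pc$, with coefficients $\pi_tX\otimes\Z_p$. Completion is exact on finitely generated nilpotent groups. By induction on $t$ and the five lemma, the homotopy groups of $\Map(X,P_tX)$ in positive degrees, at the canonical map, are therefore finitely generated and nilpotent, and those of $\Map(X,P_tX\pc)$ are their $p$-completions. In each degree, these groups are independent of $t$ for large~$t$.
\end{proof}

The next statement says that a space which looks like $B\Aut(X)$ splits off its universal cover, once we complete and pass to the limit over finite covers.

\begin{proposition}
\label{lifting}
Let $X$ be admissible, let $B$ be a pointed connected space with fundamental group $\Gamma$, and let $B\to B\Aut(X)$ be a pointed map which is an isomorphism on $\pi_i$ for $2\leq i\leq n$. There are subgroups of finite index $\Gamma\supseteq\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ with the following property. For every pointed connected $Y$ and every pointed map
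\[
Y\to\holim_s(B\Gamma_s)\pc,
\]
the induced map $Y\to(B\Gamma)\pc$ lifts to $(P_nB)\pc$.
\end{proposition}
\begin{proof}
Let $F$ be the universal cover of $P_nB$. By Lemma~\ref{aut}, its homotopy groups are finitely generated, and its map to the universal cover of $P_nB\Aut(X\pc)$ identifies the latter space with $F\pc$.

Let $\mathbf A_s$ be the space of self-equivalences of the finite tower of presheaves $Q_sX\to\cdots\to Q_1X$. We claim that $\pi_0\mathbf A_s$ is finite, and that the components of $\mathbf A_s$ are finite $p$-spaces. Finite disjoint unions of finite $p$-spaces are closed under finite homotopy limits, so it is enough to show that each $\Map(Q_aX,Q_bX)$ is such a union. The bar construction expresses this space as the totalization of a cosimplicial space. Its terms are finite products of spaces $\Map(Z,Q_bX(c))$, where $Z$ is a complex with finite skeleta. These terms are finite unions of finite $p$-spaces, and they are $b$-truncated, so that the totalization is a finite homotopy limit. This proves the claim.

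Put $\mathbf A=\holim_s\mathbf A_s$. It is the space of self-equivalences of the whole tower, and $\pi_i\mathbf A=\lim_s\pi_i\mathbf A_s$ because these groups are finite. Forming the tower and then taking its limit factors completion as
\begin{equation}
\label{factor}
B\Aut(X)\to B\mathbf A\to B\Aut(X\pc).
\end{equation}

Choose decreasing subgroups $\Gamma_s$ of finite index such that $\Gamma_s$ maps trivially to $\pi_0\mathbf A_s$ and acts trivially on $\pi_iF\otimes\F_p$ for all $i$. Then $\Gamma_s$ acts on $\pi_iF\otimes\Z_p$ through a pro-$p$ group. It thus acts nilpotently on the mod~$p$ homology groups of $K(\pi_iF,i)$, and hence on those of $F$. Let $B_s$ be the cover of $P_nB$ corresponding to $\Gamma_s$. By the fiber lemma, and passing to the limit, we obtain a fiber sequence
\begin{equation}
\label{limit}
F\pc\to\holim_s(B_s)\pc\to\holim_s(B\Gamma_s)\pc.
\end{equation}

The map $B_s\to P_nB\mathbf A_s$ is trivial on fundamental groups, so it has a unique pointed lift to the universal cover $F_s$ of its target. These lifts form a map of towers, and each $F_s$ is $p$-complete. Moreover, $\holim_sF_s$ is the universal cover of $P_nB\mathbf A$. Using the second map of~\eqref{factor}, we obtain
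\[
r:\holim_s(B_s)\pc\to\holim_sF_s\to F\pc.
\]
The restriction of $r$ to $F$ is the completion map, so its restriction to the fiber $F\pc$ of~\eqref{limit} is an equivalence. Therefore $r$ trivializes~\eqref{limit} over the component of the base point. The given map from $Y$ thus lifts to $\holim_s(B_s)\pc$, and we project it to $(P_nB)\pc$.
\end{proof}

\section{\texorpdfstring{A Euclidean bundle over $\Sigma^6BU$}{A Euclidean bundle over the sixth suspension of BU}}
\label{construction}
We fix $m\geq1$ and put $g=16m$. We write $Y_m$ for the Grassmannian of $m$-planes in $2m$-space, and $S\subseteq\cO^{2m}$ for its tautological bundle. When $Y_m$ is regarded as a space, we mean its complex points. We first map $Y_m$ to the completed classifying spaces of all the subgroups of finite index in $\Sp_{2g}(\Z)$. We then use Proposition~\ref{lifting} to turn these maps into a $p$-adic family of $6$-manifolds. Finally, we keep only the vertical tangent bundle of this family, and let $m$ go to infinity.

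\subsection{Supersingular families}
\label{supersingular}
In this subsection, we work over $\overline\F_\ell$ for a prime $\ell\neq p$. Chern characters are taken in \'etale cohomology with coefficients in $\Q_p$, and $\mathrm F$ denotes Frobenius. The splitting principle gives $\ch_j(\mathrm F^*\mathcal V)=\ell^j\ch_j(\mathcal V)$ for every vector bundle $\mathcal V$. The following construction is that of Moret-Bailly~\cite{MB} over the projective line, which was extended to projective spaces in~\cite{RS}, combined with Zarhin's trick~\cite{Zar}.

\begin{lemma}
\label{family}
There is a principally polarized abelian scheme $\mathfrak A$ of dimension $g$ over $Y_m$ such that, for every odd $j$,
\[
\ch_j(\Lie\mathfrak A)=8(\ell^j-1)\ch_j(S).
\]
\end{lemma}
\begin{proof}
Let $J$ be the constant abelian scheme over $Y_m$ whose fiber is the product of $2m$ copies of a supersingular elliptic curve. The kernel of Frobenius on $J$ is $\alpha_\ell^{2m}$, which is also the kernel of Frobenius on the vector group $\cO^{2m}$. Let $H\subseteq J$ be the kernel of Frobenius on the vector subgroup $S$, and let $a:J\to A=J/H$ be the quotient.

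The Frobenius of $J$ factors as $b\circ a$, where $b:A\to J^{(\ell)}$ is an isogeny whose kernel is the kernel of Frobenius on $\cO^{2m}/S$. Hence $\Lie(b)$ has kernel $\cO^{2m}/S$ and constant rank $m$. The composite $a^{(\ell)}\circ b$ is the Frobenius of $A$, which is zero on Lie algebras. So the image of $\Lie(b)$ lies in $\Lie H^{(\ell)}=\mathrm F^*S$, and is equal to it because the ranks agree. We obtain an exact sequence
\[
0\to\cO^{2m}/S\to\Lie A\to\mathrm F^*S\to0,
\]
and thus $\ch_j(\Lie A)=(\ell^j-1)\ch_j(S)$ for $j>0$.

The Hodge filtration of $H^1_{\mathrm{dR}}(A/Y_m)$ has graded pieces $(\Lie A)^*$ and $\Lie A^\vee$, and the conjugate filtration has their Frobenius pullbacks as graded pieces. So $\ch_j$ of this bundle is equal to $\ell^j$ times itself, and vanishes for $j>0$. It follows that $\ch_j(\Lie A^\vee)=\ch_j(\Lie A)$ for odd $j$. The abelian scheme $\mathfrak A=A^4\times(A^\vee)^4$ therefore has the required dimension and Chern characters.

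It remains to polarize it. Pulling back the product polarization along $b$ gives a polarization $\lambda:A\to A^\vee$. Choose an integer $e\geq2$ killing its kernel, and put $\mu=e\lambda^{-1}$. Since $e-1$ is a sum of four squares, there is an integral $4\times4$ matrix $\iota$ with $\iota^t\iota=\iota\iota^t=e-1$. Letting $\lambda$ and $\mu$ act diagonally, consider the symmetric homomorphism
\[
\begin{pmatrix}\lambda&\iota^t\\ \iota&\mu\end{pmatrix}:\mathfrak A\to\mathfrak A^\vee,
\qquad\text{with inverse}\qquad
\begin{pmatrix}\mu&-\iota^t\\ -\iota&\lambda\end{pmatrix}.
\]
Its pullback along the isogeny $1\times\lambda:A^8\to\mathfrak A$ is the tensor product of $\lambda$ with the positive definite matrix $\left(\begin{smallmatrix}1&\iota^t\\ \iota&e\end{smallmatrix}\right)$. It is thus a principal polarization.
\end{proof}

\subsection{Passing to characteristic zero}
A complex Grassmannian carries no non-constant family of abelian varieties. The families above can nevertheless be transported to characteristic zero as maps of $p$-complete spaces.

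\begin{proposition}
\label{grassmannian}
Let $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be subgroups of finite index in $\Sp_{2g}(\Z)$. There is a pointed map $Y_m\to\holim_s(B\Gamma_s)\pc$ which pulls $\ch_j(\Lambda)$ back to $-16\ch_j(S)$ for every odd~$j$.
\end{proposition}
\begin{proof}
Arithmetic groups have finitely generated homology, with any coefficients which are finitely generated as abelian groups~\cite{BS}. Hence the classes in $[Y_m,(B\Gamma_s)\pc]$ with the stated property form a compact set. It is enough to show that this set is non-empty for each $s$, since a compatible system of homotopy classes lifts to the homotopy limit. We fix $s$. By the congruence subgroup property~\cite{BMS}, $\Gamma_s$ contains the principal congruence subgroup $\Gamma(N)$ for some $N\geq3$.

Let $\ell$ be a prime not dividing $Np$, let $\mathbb W$ be the ring of Witt vectors of $\overline\F_\ell$, and choose an embedding $\mathbb W\subseteq\CC$. This fixes primitive roots of unity in $\mathbb W$ of all orders prime to $\ell$. Let $\mathcal A$ be the moduli scheme over $\mathbb W$ of principally polarized abelian schemes of dimension $g$ with symplectic level $N$ structure, so that $\mathcal A(\CC)\simeq B\Gamma(N)$. The Grassmannian over $\overline\F_\ell$ is simply connected. Therefore the family of Lemma~\ref{family} admits a level structure, and is classified by a morphism from $Y_m$ to the special fiber of~$\mathcal A$.

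The scheme $\mathcal A$ has a smooth proper compactification over $\mathbb W$ whose boundary is a relative divisor with normal crossings~\cite[IV.6.7]{FC}. Its \'etale cohomology with coefficients in $\Z/p^r$ therefore restricts isomorphically to that of its special fiber and to that of its complex fiber~\cite[Th.\ finitude, Appendice]{SGA}. The same is true for $Y_m$. A map of \'etale homotopy types which is an isomorphism on mod~$p$ cohomology induces a bijection on homotopy classes of maps to any finite $p$-space $Z$. Over $\CC$, such maps are the same as maps from the space of complex points~\cite[\S\S4 and~12]{AM}. Our morphism of special fibers thus induces a function from homotopy classes of maps $B\Gamma(N)\to Z$ to homotopy classes of maps $Y_m\to Z$, naturally in~$Z$.

Taking $Z=Q_tB\Gamma(N)$ for all $t$, we obtain a map $Y_m\to B\Gamma(N)\pc$, which we may deform to a pointed one. Taking for $Z$ the spaces $K(\Z/p^r,2j)$ identifies its effect on cohomology. Both $S$ and the Lie algebra of the universal abelian scheme are defined over $\mathbb W$, so their Chern classes correspond under the above isomorphisms. By Lemma~\ref{family}, the resulting map $Y_m\to(B\Gamma_s)\pc$ pulls $\ch_j(\Lambda)$ back to $8(\ell^j-1)\ch_j(S)$ for odd $j$.

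By Dirichlet's theorem, there is a sequence of primes $\ell$ not dividing $Np$ which converges to $-1$ in $\Z_p$. Any accumulation point of the corresponding classes in $[Y_m,(B\Gamma_s)\pc]$ has the required property.
\end{proof}

\subsection{Framed 6-manifolds}
\label{framed}
Let $W$ be the complement of an open disc in $\#^g(S^3\times S^3)$, and let $V$ be the complement in $W$ of one boundary point. Diffeomorphisms and embeddings of $V$ are required to fix $\partial V\cong\R^5$ to first order, and carry the weak topology. We choose a framing of $W$, and write $\Fr(V)$ for the space of framings of $V$ agreeing with it along $\partial V$.

The manifold $V$ is the union of a compact piece and of an end which becomes a half-space after rounding corners. The group of diffeomorphisms of a half-space fixing its boundary is contractible, by rescaling. By isotopy extension, it follows that $\Diff_\partial(V)\to\Emb_\partial(V,V)$ is an equivalence onto a union of components. It also follows that a diffeomorphism supported in a disc is isotopic to the identity in $\Diff_\partial(V)$. These are the self-embeddings used in~\cite{Wei15,Kup}.

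The space $\Fr(V)$ is equivalent to $(\Omega^3SO(6))^{2g}$. Its components are simply connected, because $\pi_4SO(6)=0$, and they form a torsor under $H^3(W;\pi_3SO(6))$. By Kreck's theorem~\cite{Kre}, the quotient of $\pi_0\Diff_\partial(W)$ by the diffeomorphisms supported in a disc is an extension of $\Sp_{2g}(\Z)$ by $H^3(W;I)$, where $I\cong\Z$ is the image of $\pi_3SO(3)$ in $\pi_3SO(4)$. This kernel records the effect of a diffeomorphism on the normal framings of embedded $3$-spheres. It thus acts on $\pi_0\Fr(V)$ by translation, through the injection $I\to\pi_3SO(6)\cong\Z$, and this action is free with finitely many orbits. Consequently, the stabilizer $\Gamma$ of the chosen framing in Kreck's extension maps isomorphically onto a subgroup of finite index in $\Sp_{2g}(\Z)$.

The fundamental group of the homotopy quotient $\Fr(V)/\!\!/\Diff_\partial(V)$, at the chosen framing, is the stabilizer of the class of this framing in $\pi_0\Diff_\partial(V)$. The group $\Gamma$ maps to it, and does so injectively since it acts faithfully on homology.

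\begin{definition}
We write $B$ for the connected cover of $\Fr(V)/\!\!/\Diff_\partial(V)$ with fundamental group~$\Gamma$.
\end{definition}

\begin{lemma}
\label{calculus}
For every $n$, there are an admissible presheaf $X$ and a pointed map $B\to B\Aut(X)$ which is an isomorphism on $\pi_i$ for $2\leq i\leq n$.
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the $\infty$-category whose objects are the disjoint unions of the collar $\partial V\times[0,1)$ with at most $q$ copies of $\R^6$, and whose morphisms are the embeddings fixing the boundary. For a $6$-manifold $U$ with boundary $\partial V$, we write $h_U$ for the presheaf $\Emb_\partial(-,U)$ on $\mathcal D$. The map
\[
\Emb_\partial(V,V)\to\Map(h_V,h_V)
\]
is the $q$-th approximation of embedding calculus~\cite[\S9]{BW}. The manifold $V$ is obtained from the collar by attaching handles of index $3$, and $3\leq\dim V-3$. So the connectivity of this map tends to infinity with $q$, by the convergence theorem of Goodwillie, Klein and Weiss~\cite{GW,GK}. We choose $q$ so that it is $(n+1)$-connected.

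Framings form a presheaf $\Fr$ on $\mathcal D$, and $\Map(h_V,\Fr)\simeq\Fr(V)$ because they satisfy descent for open covers. The chosen framing therefore makes $h_V$ a presheaf over $\Fr$, or equivalently a presheaf $X$ on the category $\mathcal C$ of framed objects of $\mathcal D$. This construction is natural in the framed manifold $V$, which gives the map $B\to B\Aut(X)$. Up to components, $\Omega B$ and $\Aut(X)$ are the homotopy fibers of the maps from $\Emb_\partial(V,V)$ and from $\Map(h_V,h_V)$ to $\Fr(V)$. This proves the statement about homotopy groups.

The category $\mathcal C$ has $q+1$ objects up to equivalence. Its mapping spaces, and the values of $X$, are equivalent to ordered configuration spaces of interiors of compact $6$-manifolds, and thus to finite complexes. Those of the interior of $V$ are simply connected.

Finally, for every presheaf $Z$ on $\mathcal D$, the functor $U\mapsto\Map(h_U,Z)$ is polynomial of degree at most $q$~\cite{BW}. By the Yoneda lemma, this has the following meaning. If $A_0,\dots,A_q$ are disjoint closed subsets of $U$ missing the boundary, then $h_U$ is the colimit of the presheaves of the manifolds $U\setminus\bigcup_{i\in\sigma}A_i$, for non-empty $\sigma\subseteq\{0,\dots,q\}$. We apply the handle induction of~\cite[proof of Theorem~5.1]{Wei99}. Removing parallel cocores replaces a handle of positive index by handles of lower index, and removing whole discs lowers the number of discs when it exceeds $q$. So $h_V$ is obtained from representables by finite colimits. The same is then true for $X$, since colimits of presheaves over $\Fr$ are computed on underlying presheaves.
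\end{proof}

The space $B$ carries a smooth $V$-bundle with a vertical framing. Fiberwise one-point compactification turns it into a topological $W$-bundle $E_0$ with trivialized boundary. Gluing in $B\times D^6$, we obtain an oriented topological bundle $\pi:E\to B$ with fiber $\#^g(S^3\times S^3)$. Its vertical tangent bundle is trivial on the interior of $E_0$, and hence on $E_0$. It is therefore pulled back from a bundle
\[
E/E_0=B_+\wedge S^6\to B\STop(6).
\]
Taking the adjoint, and translating it to the component of the base point, gives a map
\[
\delta:B\to\Omega^6_0B\STop(6).
\]
For $k\geq2$, let $\Omega^6L_k$ be the class of degree $4k-6$ obtained by looping $L_k$. It is primitive, so the translation does not affect it. By Proposition~\ref{signature}(ii),
\begin{equation}
\label{delta}
\delta^*(\Omega^6L_k)=\int_\pi L_k(T)=\varepsilon\,2^{2k-2}\ch_{2k-3}(\Lambda).
\end{equation}

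\subsection{The limit bundle}
The target of $\delta$ does not depend on $g$, which allows us to pass to the limit.

\begin{theorem}
\label{bundle}
For every prime $p$, there is a pointed map $\varphi:\Sigma^6BU\to B\STop(6)\pc$ such that
\[
\varphi^*L_k=2^{2k+2}\,\Sigma^6\ch_{2k-3}\qquad(k\geq2).
\]
\end{theorem}
\begin{proof}
By a theorem of Kupers~\cite[Corollary~D]{Kup}, the homotopy groups of $B\STop(6)$ are finitely generated. Hence $Z=\Omega^6_0B\STop(6)$ has finitely generated homology groups, and $Z\pc\simeq\Omega^6_0(B\STop(6)\pc)$. Consider the compact set $\Phi_m\subseteq[Y_m,Z\pc]$ of the classes which pull $\Omega^6L_k$ back to $-\varepsilon\,2^{2k+2}\ch_{2k-3}(S)$ for all $k\geq2$.

We claim that $\Phi_m$ is non-empty. Choose $n$ greater than the real dimension of $Y_m$. By Lemma~\ref{calculus}, Proposition~\ref{lifting} applies to $B$, and provides subgroups $\Gamma_s$ of finite index in $\Sp_{2g}(\Z)$. Lifting the map of Proposition~\ref{grassmannian} and composing with $\delta$, we obtain
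\[
Y_m\to(P_nB)\pc\to(P_nZ)\pc\simeq P_n(Z\pc).
\]
This map lifts to $Z\pc$ by the choice of $n$. The space $P_nB$ has finitely generated homology groups, because its universal cover does and $\Gamma$ is arithmetic. Equation~\eqref{delta} holds on $P_nB$ in degrees at most $n$, and $\ch_{2k-3}(\Lambda)$ pulls back to $-16\ch_{2k-3}(S)$. So the lift belongs to $\Phi_m$.

The standard inclusions $Y_m\subseteq Y_{m+1}$ preserve the stable class of $S$, and their union is $BU$. Restriction thus maps $\Phi_{m+1}$ to $\Phi_m$, and a point of the inverse limit gives a map $BU\to Z\pc$. Complex conjugation on $BU$ changes the sign of all the odd Chern characters. Composing with it if necessary, and taking the adjoint, we obtain~$\varphi$.
\end{proof}

When $p$ is odd, $\theta-1$ defines a map $B\STop(6)\pc\to BU\pc$, so that $\theta(\varphi)$ makes sense in $p$-adic $K$-theory. We write $\eta$ for the universal reduced class on $BU$, and $\overline\eta$ for its conjugate.

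\begin{corollary}
\label{theta}
For odd $p$, we have $\theta(\varphi)-1=2(1-\psi)\psi\bigl(\beta^3(\eta-\overline\eta)\bigr)$.
\end{corollary}
\begin{proof}
The cohomology of $\Sigma^6BU$ is torsion-free and concentrated in even degrees, so it is enough to compare Chern characters. That of $2\psi(\beta^3(\eta-\overline\eta))$ is $\sum_{k\geq2}2^{2k+2}\Sigma^6\ch_{2k-3}$. We conclude by Theorem~\ref{bundle} and~\eqref{ch-theta}, noting that $\varphi^*L_1=0$ for degree reasons.
\end{proof}

\section{Actions of groups of odd order}
\label{actions}
Let $G$ be a finite group of odd order, and let $d=2a+5$ with $a\geq1$. We now associate a coherent action in dimension $d$ to every pointed map $\xi:BG\to BU$, and in particular to every virtual representation of $G$ of dimension zero.

\subsection{Definition of the actions}
By Bott periodicity, $\xi$ gives a map $\beta^a\xi:\Sigma^{2a}BG\to BU$. For each prime $p$ dividing the order of $G$, we compose its sixth suspension with the map of Theorem~\ref{bundle} to obtain
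\[
\Sigma^{d+1}BG\to\Sigma^6BU\to B\STop(6)\pc.
\]
At the other primes we take the constant map. The space $B\STop(6)$ is simply connected with finitely generated homotopy groups, so the homotopy groups of the fiber of $B\STop(6)\to\prod_pB\STop(6)\pc$ are rational vector spaces. Since $BG$ is rationally acyclic, these maps come from a unique homotopy class of maps to $B\STop(6)$. Stabilizing, we obtain
\[
f_\xi:\Sigma^{d+1}BG\to B\STop(6)\to B\STop(d),
\]
and thus a coherent action $\alpha_M(f_\xi)$ on any compact connected oriented $d$-manifold $M$.

For a subgroup $C\subseteq G$ of prime order, we put
\[
\rho_C(\xi)=\bigl(\xi-(-1)^a\,\overline\xi\bigr)\big|_{BC}\in\widetilde K^0(BC).
\]

\begin{lemma}
\label{rho}
The pointed homotopy class of the restriction of $\alpha_M(f_\xi)$ to $BC$ determines $\rho_C(\xi)$. In particular, this restriction is essential if $\rho_C(\xi)\neq0$.
\end{lemma}
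\begin{proof}
By Proposition~\ref{detection}, the restriction determines $\theta(f_\xi)$ on $\Sigma^{d+1}BC$. The reduced $K$-theory of this space is $p$-complete, where $p$ is the order of $C$. The conjugate of $\beta^a\xi$ is $(-1)^a\beta^a\overline\xi$, so Corollary~\ref{theta} gives
\[
\theta(f_\xi)\big|_{\Sigma^{d+1}BC}-1=2(1-\psi)\psi\bigl(\beta^{a+3}\rho_C(\xi)\bigr).
\]
The group $\widetilde K^0(\Sigma^{d+1}BC)$ is torsion-free, so the operation $2(1-\psi)\psi$ is injective on it by Lemma~\ref{adams}. For the last statement, compare with $\xi=0$.
\end{proof}

\subsection{Non-kinetic actions}
It remains to choose $\xi$, and to compare the resulting bundles with Borel constructions.

\begin{theorem}
\label{main}
Let $G$ be a non-trivial finite group of odd order, and let $M$ be a compact connected oriented smooth manifold of odd dimension $d\geq7$. There are uncountably many homotopy classes of maps $BG\to B\Diff_\partial(M)$ each of which
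\begin{enumerate}[(i)]
\item factors through $B\Diff_\partial(D^d)$, and so is trivial as a topological bundle,
\item is essential on every non-trivial subgroup of $G$,
\item is non-kinetic, and remains so on every non-trivial subgroup of $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $x\neq1$ in $G$, consider the linear form $\chi\mapsto\chi(x)-(-1)^a\chi(x^{-1})$ on the lattice of virtual characters of dimension zero. Since $G$ has odd order, the elements $1$, $x$ and $x^{-1}$ lie in distinct conjugacy classes, so this form is non-zero. We choose a virtual representation $\xi$ of dimension zero outside the kernels of these finitely many forms. Then $\rho_C(\xi)\neq0$ for every subgroup $C$ of prime order.

The group $[BG,BU]$ is profinite, and hence a module over $\prod_p\Z_p$. For a unit $t=(t_p)$ of this ring and a subgroup $C$ of order $p$, we have $\rho_C(t\xi)=t_p\,\rho_C(\xi)\neq0$. The maps $\alpha_M(f_{t\xi})$ satisfy~(i) by construction, and~(ii) by Lemma~\ref{rho}. By the same lemma, and because $\widetilde K^0(BC)$ is a free $\Z_p$-module, they represent uncountably many pointed homotopy classes. Free homotopy classes are the orbits of pointed ones under the countable group $\pi_0\Diff_\partial(M)$, so there are uncountably many of those as well.

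For~(iii), suppose that the restriction to a subgroup $C$ of prime order $p$ is induced by a smooth action. We show that this action is trivial, which contradicts~(ii). If $\partial M\neq\emptyset$, this holds because the action fixes the boundary. If $M$ is closed, we use the theorem of Dwyer and Wilkerson~\cite{DW} that the graded ring $H^*(M^C;\F_p)$ is determined by the equivariant cohomology of $M$, as an algebra over $H^*(BC;\F_p)$ with its Steenrod operations. By~(i), this algebra is that of the trivial action. Hence $H^d(M^C;\F_p)\neq0$, and the closed submanifold $M^C$ is all of~$M$.
\end{proof}

The theorem applies to $M=D^d$, although $\Diff_\partial(D^d)$ is torsion-free. It also applies to closed manifolds with no symmetry of odd order.

\begin{corollary}
In every odd dimension $d\geq7$, there is a closed hyperbolic manifold with no non-trivial homeomorphism of odd order, on which every finite group of odd order has a smooth homotopy coherent action which is essential on all non-trivial subgroups.
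\end{corollary}
\begin{proof}
Long and Reid~\cite{LR} construct closed orientable hyperbolic $d$-manifolds with no non-trivial orientation-preserving isometry. By a theorem of Borel~\cite{Bor}, a finite group acting faithfully on such a manifold embeds in the outer automorphism group of its fundamental group. By Mostow rigidity, the latter has order at most~$2$. The coherent actions are given by Theorem~\ref{main}.
\end{proof}

\begin{remark}
If $d\equiv3\pmod4$, then $a$ is odd, and we can take for $\xi$ the regular representation minus its dimension. This choice makes sense for an arbitrary finite group $G$, using the constant map at the prime~$2$. The same proof then gives uncountably many non-kinetic actions on $M$, essential on every subgroup of odd prime order, for every finite group $G$ whose order is not a power of~$2$.
\end{remark}

\section{Conclusion}
\label{conclusion}
For groups of odd order and oriented manifolds of odd dimension at least~$7$, non-kinetic actions always exist, and the existence of a non-trivial coherent action puts no condition on the manifold. All these actions are obtained by pulling back one $p$-adic Euclidean bundle for each prime, and inserting the resulting disc bundle into the manifold.

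Our argument does not settle the other cases of Reinhold's question. Theorem~\ref{bundle} holds at the prime~$2$, but Proposition~\ref{detection} relies on Sullivan's orientation, which requires $2$ to be inverted. We thus do not know whether the construction gives a non-trivial coherent involution of a disc. In even dimensions, the corresponding invariant would lie in $K^1(BG)$, which is zero, and for non-orientable manifolds there is no Gysin map to compute it with. Different invariants would be needed in both cases.

Finally, the map $\varphi$ is obtained by compactness, and we have only determined its characteristic classes. It would be interesting to know whether it can be chosen so that $\xi\mapsto f_\xi$ is additive, and to find a geometric description of one of the resulting disc bundles over a lens space.

\end{document}
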